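\documentclass[10pt,aps,prd,onecolumn,nofootinbib]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\K}{\mathrm{K}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\ar}{a_\mathrm{rot}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\begin{document}

\title{Slender self-gravitating tori around rotating black holes: existence and bifurcation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Einstein-Euler equations have stationary solutions describing a slender, differentially rotating torus around a black hole of any subextremal spin. Tori with given inner and outer radii form a single curve, on which the entropy parameter attains a minimum. Below this critical value there is no slender solution; above it there are at least two, a light and a heavy one. The result covers Keplerian rotation. For nearly round cross sections the critical point is a nondegenerate fold, both in the entropy parameter and in the exponent of the rotation law.
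\end{abstract}

\maketitle

\section{Introduction}

This paper deals with a barotropic perfect fluid that circles a black hole and contributes to the gravitational field. We ask how many stationary configurations exist once the black hole, the equation of state, the rotation law and the two equatorial edges of the torus are prescribed.

The equations go back to Bardeen and Carter \cite{Bardeen,Carter}. They have been treated perturbatively \cite{Will} and numerically \cite{NE,AP,Shibata}, more recently with the rotation laws of \cite{KKMMOP,KM,Fuji}. Dyba, Kulczycki and Mach \cite{DKM} found two numerical solutions with the same edges and the same maximal density; see \cite{DMP} for magnetized tori. Kulczycki, Mach and Malec \cite{KMM} fixed the equation of state instead. They saw a light and a heavy branch, which appear to merge at a critical value of the entropy, or of the exponent $\delta$ in the rotation law. They found no solutions beyond that value. They also conjectured, but could not locate, a critical solution with the Keplerian exponent $\delta=-1/3$.

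Rigorous results are fewer. Slowly rotating stars without a black hole were constructed in \cite{Heilig}. Deformations of the Kerr spacetime are known for a scalar field \cite{CSR1,CSR2} and for collisionless matter \cite{Jabiri}; these are local branches emanating from the vacuum solution. We know of no existence theorem for a fluid torus around a black hole, and of no proof of the bifurcation.

Here both are proved for slender tori, that is, for edges $r_1<r_2$ with $r_2/r_1$ close to one. Such a torus perturbs the spacetime only slightly, yet its own gravity can dominate the tidal field of the black hole. The whole passage from light to heavy tori is therefore accessible to analysis. Slender tori are a classical approximation, without self-gravity \cite{Blaes,ABHKR} and with Newtonian self-gravity \cite{Ostriker,GN}. We classify the solutions of the limiting equation and show that each of them gives rise to exact solutions of the Einstein-Euler system. The thick disks and the tabulated equation of state of \cite{KMM} are not covered by our theorems.

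Sections \ref{sec:eq}--\ref{sec:rot} describe the field equations, the matter and the rotation laws. Section \ref{sec:con} reduces the system to a planar free-boundary problem and solves that problem. The main results, Theorems \ref{th:main} and \ref{th:fold}, are in Sec.\ \ref{sec:bif}. Section \ref{sec:kep} applies them to specific laws. It establishes the Keplerian critical solution and finds where the light Keplerian branch ends.

\section{Black hole-torus systems: equations}
\label{sec:eq}

We use geometric units and set the mass parameter of the black hole to one. Let $|a|<1$, $r_\mathrm{s}=\frac12\sqrt{1-a^2}$ and $\xi=\ln(r/r_\mathrm{s})$, where $r$ is the quasi-isotropic radius. The metric is
\begin{equation}
g=-\frac{W^2}{X}dt^2+X(d\varphi+\beta\,dt)^2+E\,(d\xi^2+d\theta^2),\qquad X=e^\chi,\quad E=\frac{Xe^{2q}}{\sin^2\theta}.
\end{equation}
The unknowns $\bg=(W,\chi,\beta,q)$ depend on the point $x=(\xi,\theta)$ of the half-strip $\Pi=[0,\infty)\times[0,\pi]$. The symbols $\nabla$, $\dv$, $\Delta$ denote the flat operators on $\Pi$, and $(v_1,v_2)^\perp=(v_2,-v_1)$.

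The subscript K marks the Kerr solution. With the Boyer-Lindquist radius $R=1+2r_\mathrm{s}\cosh\xi$ and $\Sigma=R^2+a^2\cos^2\theta$ one has
\begin{gather}
W_\K=2r_\mathrm{s}\sinh\xi\sin\theta,\qquad X_\K=\sin^2\theta\left(R^2+a^2+2a^2R\sin^2\theta/\Sigma\right),\qquad E_\K=\Sigma,\nonumber\\
\frac{X_\K^2}{W_\K}\nabla\beta_\K=(\nabla Y_\K)^\perp,\qquad Y_\K=2a(\cos^3\theta-3\cos\theta)-\frac{2a^3\cos\theta\sin^4\theta}{\Sigma}.
\end{gather}
We also write $b=\ln(W/W_\K)$, $\hat W=W/\sin\theta$ and $\hat\chi=\chi-2\ln\sin\theta$.

\subsection{Fluid equations}

The fluid has rest-mass density $\rho$, pressure $p$, specific enthalpy $h$ and four-velocity $u^t(\partial_t+\Omega\partial_\varphi)$. Put
\begin{equation}
\mathcal N=(u^t)^{-2}=\frac{W^2}{X}-X(\Omega+\beta)^2,\qquad \Phi(\bg,\Omega)=-\tfrac12\ln\mathcal N,\qquad \mathcal V=\frac{u_\varphi^2}{X}=\frac{X(\Omega+\beta)^2}{\mathcal N}.
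\end{equation}
Then $\Phi_\Omega=u^tu_\varphi$. A rotation law is a smooth function $j(\Omega;w)$ containing a free constant $w$. The Euler equations hold if
\begin{equation}
\label{bern}
\Phi_\Omega=j(\Omega;w),\qquad \ln h=C+\Phi-\int j\,d\Omega ,
\end{equation}
with a constant $C$. The continuity equation is satisfied identically.

\subsection{Field equations}

Let $\gamma$ be the $2\times2$ block of the metric along the Killing vectors, and let $D_a$ be the connection of $E(d\xi^2+d\theta^2)$. The nonzero blocks of the Ricci tensor are
\begin{equation}
R^A{}_B=-\frac{\dv(W\gamma^{-1}\nabla\gamma)^A{}_B}{2WE},\qquad
R_{ab}=-\tfrac12\delta_{ab}\Delta\ln E-D_aD_b\ln W-\tfrac14\operatorname{tr}(\gamma^{-1}\partial_a\gamma\,\gamma^{-1}\partial_b\gamma).
\end{equation}
With $\tau=X\nabla\beta/W$, the Einstein equations for $R^A{}_B$ and for the trace of $R_{ab}$ become
\begin{subequations}
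\label{sys}
\begin{align}
\Delta W&=S_1,\label{e1}\\
\Delta\chi+\nabla\ln W\cdot\nabla\chi+|\tau|^2&=S_2,\label{e2}\\
\Delta\beta+\nabla\ln(X^2/W)\cdot\nabla\beta&=S_3,\label{e3}\\
\Delta q+1-2\cot\theta\,\partial_\theta b-\nabla\ln\hat W\cdot\nabla\hat\chi+\tfrac14|\nabla\hat\chi|^2-\tfrac34|\tau|^2&=S_4,\label{e4}
\end{align}
\end{subequations}
where
\begin{equation}
\label{src}
S=8\pi E\left(2Wp,\ \ 2p-\rho h(1+2\mathcal V),\ \ 2\rho hjW^2/X^2,\ \ \rho h\mathcal V-p\right).
\end{equation}
There remains the trace-free part of $R_{ab}$, which has to vanish. Let $\zeta=\xi+i\theta$ and $\partial=\partial/\partial\zeta$. This condition reads $\mathcal H=0$, where
\begin{equation}
\label{hopf}
\mathcal H=WR_{\zeta\zeta}=\sin\theta\left\{2\,\partial(q+\hat\chi)\,\partial\hat W-\partial^2\hat W-\frac{\hat W}{2}\left[(\partial\hat\chi)^2-\frac{X^2}{W^2}(\partial\beta)^2+\frac12\right]\right\}-i\cos\theta\,\hat W\partial q .
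\end{equation}

\subsection{Boundary conditions, mass and angular momentum}

A function is called \emph{even} if it is even under reflection in each of the three sides of $\Pi$. By a \emph{solution} we mean an equatorially symmetric solution of Eqs.\ (\ref{bern}), (\ref{sys}), (\ref{src}) and $\mathcal H=0$, with a $C^2$ metric, such that:
\begin{enumerate}
\item near $\partial\Pi$ the functions $b,\hat\chi,\beta,q$ are smooth and even, and $q=0$ on the axis;
\item $\beta$ and the surface gravity $\kappa_\mathrm{H}=e^{-q-\hat\chi}\partial_\xi\hat W$ are constant at $\xi=0$;
\item $b$, $\chi-\chi_\K$, $q$, $r\beta$ and their derivatives in $(\xi,\theta)$ are $O(r^{-3/4})$.
\end{enumerate}
These are the standard conditions for a regular axis, a bifurcate Killing horizon \cite{Carter,CSR1} and an asymptotically flat end. The black hole is specified by $r_\mathrm{s}$ and by its angular momentum, which we fix to be $J_\mathrm{H}=a$ as in \cite{Shibata,KMM}. This quantity and the mass of the torus are
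\begin{equation}
J_\mathrm{H}=\frac18\int_0^\pi\frac{X^2}{W}\partial_\xi\beta\Big|_{\xi=0}d\theta,\qquad M_\mathrm{disk}=2\pi\int_\Pi\rho\,u^tWE\,d\xi\,d\theta .
\end{equation}

\section{Equations of state}
\label{sec:eos}

We consider barotropes for which $p/K$ is a fixed function of $\rho$, where $K>0$ is a parameter. In terms of an auxiliary variable $U$,
\begin{equation}
h=1+KU,\qquad \rho=f(U),\qquad p=K\int_0^Uf .
\end{equation}
Throughout the paper $f\in C^1(\mathbb R)$ vanishes for $U\le0$, $f'>0$ for $U>0$, and
\begin{equation}
\label{eos}
\lim_{U\to\infty}f(U)/U=\infty,\qquad \sup_{U\ge1}f(2U)/f(U)<\infty .
\end{equation}
This class contains all polytropes $p=K\rho^\Gamma$ with $1<\Gamma<2$, for which $f=[(\Gamma-1)U/\Gamma]^{1/(\Gamma-1)}$. It also contains smooth interpolations between such polytropes. For an ideal gas, and for radiation-dominated matter, $K$ is an increasing function of the entropy per baryon. We call it the entropy parameter.

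\section{Rotation laws near a circular orbit}
\label{sec:rot}

Fix a timelike circular equatorial geodesic of the Kerr metric. Denote its position by $x_0=(\xi_0,\pi/2)$, its quasi-isotropic radius by $r_0$, and its angular velocity by $\Omega_0>0$. Negative $a$ then means counterrotation. In this section $R$ is the radius of this orbit. Along the family of such geodesics $\Omega=\Omega_\K(R)=1/(R^{3/2}+a)$, and $u^tu_\varphi$ is a function $j_\K(\Omega)$.

Suppose that $j(\Omega_0;w_0)=j_\K(\Omega_0)$ and $\partial_wj(\Omega_0;w_0)\ne0$ for some $w_0$. At the orbit define
\begin{equation}
\Lambda=\Phi_{\Omega\Omega}-\partial_\Omega j,\qquad \Lambda_\K=\Phi_{\Omega\Omega}-j_\K' .
\end{equation}
If $\Lambda\neq0$, the first of Eqs.\ (\ref{bern}) determines $\Omega$ near $\Omega_0$ as a smooth function of $(\bg,w)$. The second takes the form
\begin{equation}
\label{Psi}
\ln h=C+\Psi(\bg,w),\qquad \Psi_\bg=\Phi_\bg .
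\end{equation}

We need the Taylor expansion of $\Psi(\bg_\K(x),w_0)$ at $x_0$. In the Kerr metric
\[
\mathcal N=1-\frac{2R}{\Sigma}(1-a\Omega\sin^2\theta)^2-(R^2+a^2)\Omega^2\sin^2\theta .
\]
At the orbit this gives $\Phi_R=\Phi_\theta=0$, $\Phi_{RR}=3\Omega_0^2/\mathcal N$ and $\Phi_{\theta\theta}=-A_2$, with $A_2$ written below. Differentiating $\Phi_R=0$ and $\Phi_\Omega=j_\K$ along the family of geodesics yields $\Phi_{RR}=-\Phi_{R\Omega}\Omega_\K'$ and $\Phi_{R\Omega}=-\Lambda_\K\Omega_\K'$. Hence $\Lambda_\K>0$ and $\Phi_{R\Omega}^2=\Lambda_\K\Phi_{RR}\ne0$. For the given law, implicit differentiation gives
\begin{equation}
\label{mixed}
\Psi_R=0,\qquad \Psi_{RR}=\Phi_{RR}-\Phi_{R\Omega}^2/\Lambda,\qquad \Psi_{Rw}=\Phi_{R\Omega}\,\partial_wj/\Lambda\neq0 .
\end{equation}
Thus $x_0$ is a critical point of $\Psi$. The Hessian in $(\xi,\theta)$ is $-\operatorname{diag}(A_1,A_2)$, where
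\begin{equation}
\label{A}
A_1=\frac{3\Omega_0^2}{\mathcal N}(R^2-2R+a^2)\left(\frac{\Lambda_\K}{\Lambda}-1\right),\qquad
A_2=\frac{\Omega_0^2}{\mathcal N}\left(R^2-4a\sqrt R+3a^2\right).
\end{equation}
The last bracket equals $\mathcal N/(R\Omega_0^2)+3(\sqrt R-a)^2$, so $A_2>0$. We call the rotation law \emph{admissible} at $r_0$ if $A_1>0$, that is, if
\begin{equation}
\label{adm}
0<\Lambda<\Lambda_\K .
\end{equation}
Examples are given in Sec.\ \ref{sec:kep}. We put $Q(y)=\frac12(A_1y_1^2+A_2y_2^2)$.

\section{Parametrization and construction of solutions}
\label{sec:con}

The edges of the torus will be $r_1=r_0e^{-\eps}$ and $r_2=r_0e^{\eps}$, with $\eps$ small. The constants $C$ and $w$ are unknowns, as in \cite{KMM}. We first solve the field equations for prescribed sources, and then make the sources consistent with the metric. Standard elliptic estimates \cite{GT} are used freely.

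\subsection{The metric generated by given sources}

Let $D$ be a small closed disc centered at $x_0$, and let $G(x)=(2\pi)^{-1}\ln|x|$. Sources in $L^4(D)$ are extended by zero. Then $G*S\in W^{2,4}_\mathrm{loc}\subset C^{1,1/2}_\mathrm{loc}$.

\begin{proposition}
\label{pr:metric}
For small $S\in L^4(D)^4$, Eqs.\ (\ref{sys}) have a solution $\bg(S)$ with the following properties. Near $\partial\Pi$ the functions $b,\hat\chi,\beta$ are smooth and even. The shift $\beta$ is constant on the horizon, and $J_\mathrm{H}=a$. The function $q$ vanishes on the axis and is even in $\xi$. All fields decay as in Sec.\ \ref{sec:eq}. The solution is unique near the Kerr metric, in the norms introduced in the proof. On $D$,
\begin{equation}
\label{split}
\bg(S)=\bg_\K+G*S+\mathcal R(S),
\end{equation}
where $\mathcal R$ is a smooth map into $C^2(D)^4$ and $\mathcal R(0)=0$.
\end{proposition}

The proof uses the harmonic map formulation of \cite{Carter,Weinstein}, with the twist corrected for the presence of matter as in \cite{CSR1,CSR2}.

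\begin{proof}
\emph{Step 1: function spaces.} Let $\mathcal X^l$ be the space of even functions whose product with $\cosh^{3/4}\xi$ has finite $C^{l,1/2}$ norm. Let $\mathcal X^l_0$ consist of those that vanish on the axis. The operator
\[
\mathcal D=W_\K^{-1}\dv W_\K\nabla=\partial_\xi^2+\coth\xi\,\partial_\xi+\partial_\theta^2+\cot\theta\,\partial_\theta
\]
is the Laplacian of $\mathbb H^2\times\mathbb S^2$ acting on functions invariant under rotations of both factors. On $ve^{2i\varphi}$ this Laplacian acts as $\mathcal D-4/\sin^2\theta$.

Elements $\eta\in\mathcal X^l$, and products $ve^{2i\varphi}$ with $v\in\mathcal X_0^l$, are exactly the functions of these two symmetry types in the weighted $C^{l,1/2}$ space of $\mathbb H^2\times\mathbb S^2$. This is seen by induction on $l$. In polar coordinates $(\theta,\varphi)$ the two complex Cartesian derivatives of $ve^{im\varphi}$ are $(v'\mp mv/\theta)e^{i(m\pm1)\varphi}$, and dividing by $\theta$ a function that vanishes at $\theta=0$ costs one derivative.

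\emph{Step 2: reduction.} Let $W-W_\K$ be the Dirichlet Green potential of $S_1$ in $\Pi$. It is harmonic outside $D$, extends oddly across $\partial\Pi$, and is $O(e^{-\xi})$. So $b$ is smooth and even outside $D$, and it is $O(e^{-2\xi})$. The difference $W-W_\K-G*S_1$ is harmonic near $D$.

Let $\hat GS$ be $G*S$ multiplied by a fixed, equatorially symmetric cutoff, equal to one near $D$ and supported in the interior of $\Pi$. Then $\Delta\hat GS-S$ is smooth. We look for $\chi$ and $\beta$ in the form
\begin{gather}
\chi=\chi_\K+\tilde\eta,\qquad \tilde\eta=\eta+\hat GS_2,\qquad \nabla\beta=\frac{WX_\K}{X^2}\,\bt^\perp,\label{ansatz}\\
\bt=\bt_\K+\nabla v+v\nabla\chi_\K-Z^\perp/X_\K,\qquad \bt_\K=\nabla Y_\K/X_\K,\nonumber
\end{gather}
with $(\eta,v)\in\mathcal X^2\times\mathcal X^2_0$. Here, writing $\mathcal S=X^2S_3/W$,
\[
Z=\nabla\hat G\mathcal S-\left(\int_0^\xi(\Delta\hat G\mathcal S-\mathcal S)\,d\xi',\ 0\right).
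\]
The field $Z$ is bounded, of class $C^{0,1/2}$, and zero near $\partial\Pi$. Its divergence is $\mathcal S$ and its curl is smooth. Since $X^2\nabla\beta/W=[\nabla(Y_\K+X_\K v)]^\perp+Z$, Eq.\ (\ref{e3}) holds automatically, and $J_\mathrm{H}=\frac18[Y_\K]_{\theta=0}^{\pi}=a$. Conversely, Eq.\ (\ref{e3}) and $J_\mathrm{H}=a$ define $v$ for any regular metric.

Equation (\ref{e2}) and the integrability condition for $\beta$ now read
\begin{equation}
\label{red}
\begin{aligned}
\mathcal D\tilde\eta-S_2+\nabla b\cdot\nabla(\chi_\K+\tilde\eta)+e^{-2\tilde\eta}|\bt|^2-|\bt_\K|^2&=0,\\
W_\K^{-1}\dv(W_\K\bt)+\nabla(b-2\tilde\eta-\chi_\K)\cdot\bt&=0 .
\end{aligned}
\end{equation}
The field $\bt_\K$ is smooth and $O(e^{-2\xi})$, and both $\bt_\K$ and $\bt$ vanish on the axis. The functions $\bt_\K\cdot\nabla\chi_\K$ and $|\nabla\chi_\K|^2-4/\sin^2\theta$ are smooth, even and bounded. The rough sources cancel in $\mathcal D\hat GS_2-S_2$ and do not occur in $\dv Z^\perp$. Therefore the left-hand sides of Eqs.\ (\ref{red}) define a smooth map of $(\eta,v,S)$ into $\mathcal X^0\times\mathcal X_0^0$. It vanishes at the origin.

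\emph{Step 3: the linearization.} Using $\mathcal D\chi_\K=-|\bt_\K|^2$, the derivative of this map in $(\eta,v)$ at the origin is
\begin{align*}
L_1&=\mathcal D\eta-2|\bt_\K|^2\eta+2\,\bt_\K\cdot(\nabla v+v\nabla\chi_\K),\\
L_2&=\mathcal Dv-(|\bt_\K|^2+|\nabla\chi_\K|^2)v-2\,\bt_\K\cdot\nabla\eta .
\end{align*}
Let $n=(\eta^2+v^2)^{1/2}$. Expanding the squares gives Carter's identity,
\begin{equation}
\tfrac12\mathcal Dn^2=\eta L_1+vL_2+|\nabla\eta+v\bt_\K|^2+|\nabla v-\eta\bt_\K|^2+|\eta\bt_\K-v\nabla\chi_\K|^2 .
\end{equation}
The first two squares dominate $|\nabla n|^2$. Hence $\mathcal Dn\ge-(L_1^2+L_2^2)^{1/2}$ wherever $n>0$. Moreover
\[
\mathcal D\cosh^{-3/4}\xi\le-\tfrac3{16}\cosh^{-3/4}\xi .
\]
The maximum principle on $\mathbb H^2\times\mathbb S^2$ bounds the weighted supremum of $n$ by that of $(L_1,L_2)$. Schauder estimates for $\eta$ and $ve^{2i\varphi}$ then bound the norm of $(\eta,v)$ in $\mathcal X^2\times\mathcal X_0^2$ by the norm of $(L_1,L_2)$ in $\mathcal X^0\times\mathcal X^0_0$.

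The same estimate holds, uniformly, if we first scale $\bt_\K$ down to zero and then deform $|\nabla\chi_\K|^2$ linearly into $4/\sin^2\theta$. The final operator is the Laplacian acting on $\eta$ and on $ve^{2i\varphi}$. It is onto, by exhaustion with the above barrier. By the method of continuity $(L_1,L_2)$ is an isomorphism. The implicit function theorem gives a locally unique solution $(\eta,v)$ of Eqs.\ (\ref{red}), smooth in $S$. Outside $D$, repeated use of the Schauder estimates shows that it is smooth and that all derivatives decay.

\emph{Step 4: $\beta$ and $q$.} Near the axis $v$, $\bt_\xi$ and $\bt_\theta$ are smooth multiples of $\sin^2\theta$, $\sin^2\theta$ and $\sin\theta$, respectively. Near $\partial\Pi$ the factor $WX_\K/X^2$ is a smooth even multiple of $\sinh\xi/\sin\theta$. Integrating Eq.\ (\ref{ansatz}) from infinity thus gives a function $\beta=O(e^{-7\xi/4})$ that is smooth and even near $\partial\Pi$ and constant at $\xi=0$. By Eq.\ (\ref{e3}), $\Delta(\beta-G*S_3)$ is of class $C^{0,1/2}$ near $D$ and depends smoothly on $S$. This proves Eq.\ (\ref{split}) for $\beta$.

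Finally, Eq.\ (\ref{e4}) prescribes $\Delta(q-q_\K-\hat GS_4)$ as an element of $\mathcal X^0$ that depends smoothly on $S$. We solve it on $\mathbb R\times[0,\pi]$ with zero Dirichlet data. The Green function of this strip decays like $e^{-|\xi-\xi'|}$, so the solution belongs to the weighted $C^{2,1/2}$ space. It is even in $\xi$.
\end{proof}

By uniqueness, $\bg(S)$ is equatorially symmetric if $S$ is. We have not yet shown that $q$ is even across the axis, or that $\kappa_\mathrm{H}$ is constant. Both facts follow from the Bianchi identity, which is used in a similar way in \cite{AKR,CSR1}.

\begin{proposition}
\label{pr:bianchi}
Suppose that $S$ is equatorially symmetric and supported in the interior of $D$. Suppose also that it is given by Eq.\ (\ref{src}) for a fluid obeying Eqs.\ (\ref{bern}) in the metric $\bg(S)$, with $\rho,p\in C^1$. Then $\bg(S)$ is a solution in the sense of Sec.\ \ref{sec:eq}.
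\end{proposition}

\begin{proof}
The sources are $C^1$, so the metric is $C^2$. By Eqs.\ (\ref{sys}), the difference of the two sides of the Einstein equations reduces to the trace-free part of $R_{ab}$. By the Bianchi identity and the Euler equations this tensor has zero divergence, in the sense of distributions. This means that $\mathcal H$ is holomorphic inside $\Pi$.

Equation (\ref{hopf}) shows that $\mathcal H$ is continuous up to $\partial\Pi$, with boundary values
\[
\mathcal H=-\tfrac12\cos\theta\,\hat W\,\partial_\theta q\quad\text{on the axis},\qquad
\mathcal H=\tfrac i2\,\partial_\xi W\,\partial_\theta\ln\kappa_\mathrm{H}\quad\text{at }\xi=0 .
\]
These values are real and imaginary, respectively. By Schwarz reflection $\mathcal H$ extends to an entire function with period $2\pi i$. It vanishes for the Kerr metric, so Eq.\ (\ref{hopf}) gives $\mathcal H=O(e^{|\xi|/4})$. Its Laurent series in $e^\zeta$ therefore reduces to a constant, which is both real and imaginary. Thus $\mathcal H=0$.

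It follows that $\kappa_\mathrm{H}$ is constant and that $\partial_\theta q=0$ on the axis. The even extension of $q$ solves Eq.\ (\ref{e4}) and is smooth there.
\end{proof}

\subsection{The slender limit}

Put $x=x_0+\eps y$, with $y$ in a fixed closed disc $\mathcal B$ centered at the origin. Let $S(x)=\sigma(y)$, where $\sigma$ is even in $y_2$ and vanishes outside $\mathcal B$. Then $\|S\|_{L^4}\le\mathrm{const}\,\eps^{1/2}\sup|\sigma|$, and Eq.\ (\ref{split}) gives
\begin{equation}
\bg(x)=\tilde\bg(x)+\eps^2(G*\sigma)(y),\qquad \tilde\bg=\bg_\K+\mathcal R(S)+\frac{\eps^2\ln\eps}{2\pi}\int\sigma\,dy .
\end{equation}
For bounded $\sigma$, the difference $\tilde\bg-\bg_\K$ and its derivatives with respect to $\sigma$ are $O(\eps^{1/2})$ in $C^2(D)$.

Let $\tilde\Psi(x)=\Psi(\tilde\bg(x),w)$. We replace the unknowns $C,w$ by $c_0,c_1$, defined by
\[
C+\tilde\Psi(x_0)=\eps^2c_0,\qquad \partial_\xi\tilde\Psi(x_0)=\eps c_1 .
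\]
By Eq.\ (\ref{mixed}), the second relation determines $w$ near $w_0$ as a smooth function of $\tilde\bg$ and $\eps c_1$. Equatorial symmetry gives $\partial_\theta\tilde\Psi(x_0)=0$. Taylor's formula turns Eq.\ (\ref{Psi}) into the exact relation
\begin{equation}
\label{taylor}
\frac{\ln h}{\eps^2}=c_0+c_1y_1+\int_0^1(1-t)\,\nabla^2\tilde\Psi(x_0+t\eps y)(y,y)\,dt+\int_0^1\Psi_\bg(\tilde\bg+t\eps^2G*\sigma,w)\,dt\cdot G*\sigma .
\end{equation}
Consequently, as $\eps\to0$,
\begin{equation}
\label{limit}
\eps^{-2}\ln h\ \longrightarrow\ c_0+c_1y_1-Q(y)+\Psi_\bg\cdot G*\sigma ,
\end{equation}
where $\Psi_\bg$ is now evaluated on the orbit. The convergence is uniform for bounded $(\sigma,c_0,c_1)$. It includes the derivatives with respect to these variables and to any smooth parameter of the rotation law. It holds in $C^1(\mathcal B)$, because the $y$-gradient of the first integral in Eq.\ (\ref{taylor}) is $\int_0^1\nabla^2\tilde\Psi(x_0+t\eps y)\,y\,dt$.

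Now let $K=\eps^2k$, with $k$ bounded. Then $h\to1$ and $p\to0$, and the sources (\ref{src}) tend to $\mathbf s\rho$, where
\[
\mathbf s=8\pi R^2\left(0,\ -(1+2\mathcal V),\ 2jW^2/X^2,\ \mathcal V\right)
\]
is evaluated on the orbit. We have $\Psi_\chi=\frac12(1+2\mathcal V)$, $\Psi_\beta=j$, $\Psi_q=0$ and $j^2W^2/X^2=\mathcal V(1+\mathcal V)$. Therefore
\begin{equation}
\label{newton}
\Psi_\bg\cdot\mathbf s=4\pi R^2\left[-(1+2\mathcal V)^2+4\mathcal V(1+\mathcal V)\right]=-4\pi R^2 .
\end{equation}
The self-gravity of the cross section is thus Newtonian, however close the orbit is to the black hole. With $F=4\pi R^2f$, the limiting equations are
\begin{equation}
\label{lim2}
kU=c_0+c_1y_1-Q-G*F(U),\qquad U(\pm1,0)=0 .
\end{equation}

\subsection{The cross section}

In this subsection $A_1,A_2>0$. Rescaling $y$ by $\sqrt k$ removes $k$ from the first of Eqs.\ (\ref{lim2}). We study the resulting equation without prescribing the edges. The first lemma uses moving planes \cite{GNN} in integral form \cite{CLO}.

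\begin{lemma}
\label{le:sym}
Let $U\in C^1(\mathbb R^2)$ satisfy $U=\mathrm{const}-Q(y_1-t_0,y_2)-G*\varrho$, where $\varrho=F(U)$ in $\mathcal B$ and $\varrho=0$ outside. Suppose that $U\le0$ on $\partial\mathcal B$. Then $U$ is symmetric about the lines $y_1=t_0$ and $y_2=0$, and
\begin{equation}
\label{mono}
-\partial_1U\ge A_1(y_1-t_0)\quad(y_1\ge t_0),\qquad -\partial_2U\ge A_2y_2\quad(y_2\ge0).
\end{equation}
\end{lemma}

\begin{proof}
We may assume $t_0\ge0$. Let $y^t$ be the mirror image of $y$ in the line $y_1=t$. For $y_1>t$,
\[
U(y^t)-U(y)=2A_1(t-t_0)(y_1-t)+\int_{y_1'>t}\left[G(y^t-y')-G(y-y')\right]\left[\varrho(y'^t)-\varrho(y')\right]dy' ,
\]
and the first bracket is positive.

Take $t>t_0$, and suppose that $U(y^t)\ge U(y)$ for all $y\in\mathcal B$ with $y_1>t$. Such points have $y^t\in\mathcal B$, so the second bracket is nonnegative. It follows that
\[
\frac{U(y^t)-U(y)}{y_1-t}\ge2A_1(t-t_0)>0\qquad(y_1>t).
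\]
This quotient is continuous in $(t,y)$ up to $y_1=t$, so the supposition persists for nearby $t$. It is also a closed condition, and it is vacuous for large $t$. Hence it holds for all $t>t_0$. Letting $y_1\to t$ gives the first inequality in (\ref{mono}). Letting $t\to t_0$ gives $\varrho(y^{t_0})\ge\varrho(y)$ for $y_1>t_0$.

The boundary condition implies $\int\varrho\,\partial_1U=0$, and $\int\varrho\,\partial_1G*\varrho=0$ by antisymmetry. Thus $\int(y_1-t_0)\varrho=0$. This forces $\varrho(y^{t_0})=\varrho(y)$. The variable $y_2$ is treated in the same way.
\end{proof}

We center the solution at the origin and prescribe its central value $\mu$:
\begin{equation}
\label{P}
U=\mu-Q-G*F(U)+\big(G*F(U)\big)(0),\qquad F(U)\ \text{compactly supported}.
\end{equation}
By Lemma \ref{le:sym}, every solution is even in both variables and obeys $U\le\mu-Q$. Put $V=F'(U)\ge0$.

\begin{lemma}
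\label{le:half}
Let $\phi\ge0$ be a Lipschitz function on one of the half-planes $\pm y_i\geq0$. Suppose that $\phi$ vanishes on the boundary, $\phi=o(|y|)$ at infinity, and $-\Delta\phi\le V\phi$. Then $\phi=0$.
\end{lemma}

\begin{proof}
Consider $y_1>0$, with Dirichlet Green operator $\mathcal G$. Differentiating Eq.\ (\ref{P}) shows that $\nu=-\partial_1U$ satisfies $\nu=A_1y_1+\mathcal G(V\nu)$. The second derivatives of $U$ are bounded, so $c\,\nu\le A_1y_1\le\nu$ for some $c>0$. The Phragm\'en-Lindel\"of principle gives $\phi\le\mathcal G(V\phi)$.

Let $t$ be the least constant with $\phi\le t\nu$. It is finite because $\phi$ is Lipschitz. Then $\phi\le t\,\mathcal G(V\nu)\le t(1-c)\nu$, so $t=0$.
\end{proof}

The next lemma adapts to the whole plane a nodal argument known for symmetric bounded domains \cite{HK,DGP}.

\begin{lemma}
\label{le:nodal}
Let $\psi=\mathrm{const}-G*(V\psi)$ be even in $y_1$ and $y_2$. If $\psi(0)=0$, then $\psi\equiv0$.
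\end{lemma}

\begin{proof}
Suppose that $\psi\not\equiv0$, and let $\mathcal O$ be a component of $\{\psi\ne0\}$. Apply Lemma \ref{le:half} to $|\psi|$ restricted to $\mathcal O$ and extended by zero. It shows that $\mathcal O$ lies in none of the four half-planes. So $\mathcal O$ contains a path joining the two coordinate axes. Fold this path into one quadrant and reflect it. The result is a closed curve in $\mathcal O$ that winds around the origin.

By the Hartman-Wintner theorem \cite{HW}, near the origin $\psi$ equals a nonzero homogeneous harmonic polynomial of positive degree, up to terms of higher order. Hence two components, of opposite signs, have the origin in their closures. Each of them is connected, avoids the closed curve contained in the other, and has points enclosed by that curve. So each of the two curves is enclosed by the other, which is impossible.
\end{proof}

\begin{proposition}
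\label{pr:curve}
For every $\mu>0$, Eq.\ (\ref{P}) has exactly one solution $U_\mu$, and it is $C^1$ in $\mu$. Define the half-width $\ell(\mu)>0$ by $U_\mu(\ell,0)=0$. Then $\ell\to0$ both for $\mu\to0$ and for $\mu\to\infty$. The quantity $\ell^{-2}\int F(U_\mu)$ tends to $0$ and to $\infty$ in these two limits, respectively.
\end{proposition}

\begin{proof}
Let $0\le\mu\le\mu_1$, and take $\mathcal B$ with the ellipse $Q\le\mu_1$ in its interior. Regard Eq.\ (\ref{P}) as an equation for a continuous function on $\mathcal B$ that is even in both variables and negative on $\partial\mathcal B$. The bound $U\le\mu-Q$ makes the set of solutions compact. The linearization is the identity plus a compact operator, and it is injective by Lemma \ref{le:nodal}. The number of solutions is therefore independent of $\mu$. For $\mu=0$ the only solution is $U=-Q$. This proves existence, uniqueness and differentiability. The function $\ell$ is $C^1$ by (\ref{mono}).

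The function $\mu-U$ is nonnegative, vanishes at the origin, and has Laplacian between $0$ and $A_1+A_2+F(\mu)$. Harnack's inequality gives $\mu-U\le C_0[A_1+A_2+F(\mu)]\,|y|^2$, with a universal $C_0$. Therefore $U\ge\mu/2$ on the square $[-d,d]^2$, where
\[
d^2=\frac{\mu}{4C_0[A_1+A_2+F(\mu)]} .
\]
Thus $d^2\le\ell^2\le2\mu/A_1$. Also $\int F(U)\le2\pi\mu F(\mu)/\sqrt{A_1A_2}$. These bounds settle the limit $\mu\to0$.

For large $\mu$, evaluate Eq.\ (\ref{P}) at $(\ell,0)$:
\[
\mu\ge\big(G*F(U)\big)(\ell,0)-\big(G*F(U)\big)(0).
\]
Write $F(U)$ as an integral of the characteristic functions of its superlevel sets. By Lemma \ref{le:sym}, each of these sets is a union of segments $[-s,s]\times\{y_2\}$ with $s\le\ell$. One segment contributes to the right-hand side the nonnegative amount
\[
I=\frac1{4\pi}\int_0^\ell\ln\frac{(y_1+s)^2+y_2^2}{(y_1-s)^2+y_2^2}\,dy_1 .
\]
For levels below $F(\mu/2)$ and $|y_2|\le d$ we have $s\ge d$. The integrand is then at least $2sy_1/(y_1+s)^2$, and
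\[
I\ge\frac s{2\pi}\int_0^{\ell/s}\frac{t\,dt}{(1+t)^2}\ge\frac s{8\pi}\ln\left(1+\frac\ell s\right)\ge\frac d{8\pi}\ln\left(1+\frac\ell d\right).
\]
Hence $4\pi\mu\ge F(\mu/2)\,d^2\ln(1+\ell/d)$. The second condition in (\ref{eos}) shows that $\ell/d$ is bounded, and the first shows that $d\to0$. Finally, $\ell^{-2}\int F(U)\ge4F(\mu/2)\,d^2/\ell^2\to\infty$.
\end{proof}

\section{Existence of the two branches and their bifurcation}
\label{sec:bif}

Denote by $\rho_\mathrm{c}=f(\mu)$ the density on the central circle $r=r_0$, $\theta=\pi/2$. Define
\begin{equation}
k_0(\rho_\mathrm{c})=\ell(\mu)^{-2},\qquad M_0(\rho_\mathrm{c})=2\pi\,(u^tWE)\big|_{x_0}\,\ell(\mu)^{-2}\int f(U_\mu)\,dy .
\end{equation}
By Proposition \ref{pr:curve}, $k_0$ tends to infinity at both ends of $(0,\infty)$, while $M_0$ goes from $0$ to $\infty$.

Statements about uniqueness and nonexistence need a class of competitors. We call a solution \emph{$L$-slender} if:
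\begin{enumerate}
\item its metric, $w$ and $\Omega$ lie in the neighborhoods of $\bg_\K$, $w_0$ and $\Omega_0$ used above, which do not depend on $\eps$;
\item the fluid fills the part of the disc $|x-x_0|\le L\eps$ in which Eq.\ (\ref{Psi}) gives $h>1$, and $h\le1$ on the boundary of that disc;
\item the fluid meets the equator in the interval $r_1<r<r_2$;
\item $\rho\le L$ and $K\le L\eps^2$.
\end{enumerate}
The constant $L$ can be arbitrarily large.

\begin{theorem}
\label{th:main}
Let $|a|<1$, let the equation of state be as in Sec.\ \ref{sec:eos}, and let the rotation law be admissible at $r_0$. Fix $L>\min k_0$ and a compact interval $J\subset(0,\infty)$ such that $k_0>L+1$ outside its interior. For all sufficiently small $\eps$ the following hold.

(i) There is a $C^1$ curve of solutions of the Einstein-Euler equations, parametrized by $\rho_\mathrm{c}\in J$. Each describes a black hole with $J_\mathrm{H}=a$, surrounded by a solid torus with edges $r_0e^{\mp\eps}$. As $\eps\to0$,
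\[
K/\eps^2\to k_0,\qquad M_\mathrm{disk}/\eps^2\to M_0\qquad\text{in }C^1(J).
\]

(ii) Every $L$-slender solution lies on this curve.

(iii) Along the curve, $K$ attains its minimum $K_*=\eps^2(\min k_0+o(1))$ at an interior point $\rho_*$. For $K<K_*$ there is no $L$-slender solution. For every $K\in(K_*,L\eps^2]$ there are at least two solutions, a light one with $\rho_\mathrm{c}<\rho_*$ and a heavy one with $\rho_\mathrm{c}>\rho_*$. The ratio of their masses can be made arbitrarily large by taking first $L$ and $K/\eps^2$ large, and then $\eps$ small.
\end{theorem}

\begin{proof}
(i) Choose $\mathcal B$ of radius larger than $L$, with all the sets $\{y:U_\mu(\ell y)\ge0\}$, $f(\mu)\in J$, in its interior. The unknowns are $\sigma\in C(\mathcal B)^4$, even in $y_2$, and the numbers $c_0,c_1,k$. They determine $h$ by Eq.\ (\ref{taylor}), and hence $U=(h-1)/(\eps^2k)$. We must solve
\begin{equation}
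\label{fixed}
\sigma=\text{the sources (\ref{src})},\qquad U(\pm1,0)=0,\qquad U(0)=\mu .
\end{equation}
By Eqs.\ (\ref{limit}) and (\ref{newton}), this system converges as $\eps\to0$ to $\sigma=\mathbf sf(U)$, Eqs.\ (\ref{lim2}), and $U(0)=\mu$. The convergence includes first derivatives, and it is uniform on bounded sets on which $k$ is bounded away from zero. The limiting system is solved by
\[
U(y)=U_\mu(\ell y),\qquad k=\ell^{-2},\qquad c_1=0 .
\]

Its linearization is a Fredholm operator of index zero. We show that the kernel is trivial. Denote the variations by dots, and use $\ell y$ as the independent variable. An element of the kernel satisfies
\[
\dot U+(\dot k/k)U_\mu=\mathrm{const}+c\,y_1-G*(V\dot U),\qquad \dot U(0)=\dot U(\pm\ell,0)=0,
\]
where $c$ is proportional to $\dot c_1$. Applying $y\cdot\nabla$ to Eq.\ (\ref{P}) gives
\[
y\cdot\nabla U_\mu=2U_\mu+\mathrm{const}-G*(V\,y\cdot\nabla U_\mu).
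\]
Hence the function
\[
\psi=\dot U+\frac{\dot k}{2k}\,y\cdot\nabla U_\mu+\frac c{A_1}\,\partial_1U_\mu
\]
satisfies $\psi=\mathrm{const}-G*(V\psi)$ and $\psi(0)=0$. Its part even in $y_1$ vanishes by Lemma \ref{le:nodal}. Its odd part vanishes by Lemma \ref{le:half}, applied to the absolute value. Evaluating $\psi$ at $(\pm\ell,0)$, where $\partial_1U_\mu\ne0$, gives $\dot k=c=0$. So $\dot U=0$, and the remaining variations vanish too.

The limiting curve is compact. The implicit function theorem therefore gives, for small $\eps$, a $C^1$ curve of solutions of Eqs.\ (\ref{fixed}). It converges in $C^1(J)$ and is unique in a fixed neighborhood of the limiting curve.

The profiles $U$ converge in $C^1(\mathcal B)$, and in the limit $y\cdot\nabla U<0$ away from the origin. So $\{U>0\}$ is a star-shaped domain with $C^1$ boundary, compactly contained in $\mathcal B$, which meets the equator in $(-1,1)$. In particular $\rho,p\in C^1$, and Proposition \ref{pr:bianchi} applies.

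(ii) Suppose that the claim fails along a sequence $\eps\to0$. The sources $\sigma$ are bounded, and so are the two integrals in Eq.\ (\ref{taylor}). The conditions $h(\pm1,0)=1$ then bound $c_0$ and $c_1$. Along a subsequence $c_0$, $c_1$ and $k$ converge, $4\pi R^2\rho$ converges weakly to a bounded function $\varrho\ge0$, and
\[
\eps^{-2}\ln h\to H=c_0+c_1y_1-Q-G*\varrho\quad\text{in }C^1(\mathcal B),\qquad H(\pm1,0)=0 .
\]

Suppose that $k\to0$. Since $\rho\le L$, we get $H\le0$ for $|y|\le L$, and $\varrho=0$ where $H<0$. The set $\{H=0\}$ has measure zero, because $H\in W^{2,4}$ and $\Delta H\le-A_1-A_2$. Thus $\varrho=0$. But then $H(0)=A_1/2>0$, a contradiction.

So the limit of $k$ is positive. The function $U=H/k$ satisfies $\varrho=F(U)$ for $|y|\le L$, and $U\le0$ for $|y|=L$. After rescaling, Lemma \ref{le:sym} applies. Monotonicity and $U(\pm1,0)=0$ force $c_1=0$, and then $U<0$ for $|y|>L$. By Proposition \ref{pr:curve}, $U(y)=U_\mu(\ell y)$ for some $\mu>0$, with $\ell^{-2}=k\le L$. Hence $f(\mu)$ is interior to $J$.

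For small $\eps$ the set $\{h>1\}\cap\mathcal B$ is connected and avoids the circle $|y|=L$. It therefore coincides with the fluid region. Our solutions thus satisfy Eqs.\ (\ref{fixed}) and converge uniformly to a point of the limiting curve. The uniqueness obtained in (i) gives a contradiction.

(iii) For small $\eps$ we have $K>L\eps^2$ at both ends of $J$, and $K<L\eps^2$ somewhere inside. The statements on existence and nonexistence follow from (i), (ii) and the intermediate value theorem. For large $K/\eps^2$ one of the two values of $\rho_\mathrm{c}$ is close to zero and the other is large. The limits of $M_0$ give the last claim.
\end{proof}

We now determine the shape of the curve near the critical solution. The convexity argument below is of the kind used in \cite{CR}.

\begin{theorem}
\label{th:fold}
Assume in addition that $f\in C^2(\mathbb R)$ and $f''>0$ for $U>0$. There is a constant $c_*>0$, depending on $f$ and on the orbit, such that the following hold for $|A_1/A_2-1|<c_*$ and small $\eps$.

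(i) The minimum of $K$ is attained at one point only, and it is nondegenerate. For $K$ slightly larger than $K_*$ the curve contains exactly two solutions. Their masses satisfy
\[
M_\mathrm{disk}/M_\mathrm{disk}^*-1\sim\pm\,\mathrm{const}\,\sqrt{K/K_*-1}\qquad(K\to K_*),
\]
with a nonzero constant, where $M_\mathrm{disk}^*$ is the mass of the critical torus.

(ii) Let the rotation law depend smoothly on a parameter $\delta$, with $\partial_\delta A_1>0$. Then $dK_*/d\delta>0$. Fix $K=K_*(\delta_*)$ and let $\delta$ be close to $\delta_*$. The curve contains two solutions for $\delta<\delta_*$, one for $\delta=\delta_*$, and none for $\delta>\delta_*$. The two masses differ by an amount of order $\sqrt{\delta_*-\delta}$.

For polytropes the assumption on $f$ means $1<\Gamma<3/2$, and $c_*$ depends only on $\Gamma$.
\end{theorem}

\begin{proof}
Let first $A_1=A_2$. By uniqueness $U_\mu$ is radial. The function $\psi=\partial_\mu U_\mu$ solves $-\Delta\psi=V\psi$ with $\psi(0)=1$, and
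\[
\ell'(\mu)=\psi(\ell)/|U_\mu'(\ell)| .
\]
For small $\mu$, $\psi>0$ on $[0,\ell]$. Since $\ell\to0$ as $\mu\to\infty$, the derivative $\ell'$ has a first zero $\mu_*$. A nontrivial solution of the radial equation has no double zeros. By continuity in $\mu$, at $\mu_*$ we have $\psi>0$ on $[0,\ell)$, $\psi(\ell)=0$ and $\psi'(\ell)<0$.

From now on $\mu=\mu_*$ in $\psi$, $V$ and $\ell$. For any radial $\phi$, Green's formula gives
\begin{equation}
\label{green}
\int_{|y|<\ell}\psi\,(-\Delta\phi-V\phi)\,dy=2\pi\ell\,\psi'(\ell)\,\phi(\ell).
\end{equation}
So $\phi(\ell)<0$ whenever $-\Delta\phi-V\phi$ is nonnegative and not identically zero in the disc. We use this three times.

First take $\phi=U_\mu-U_{\mu_*}$ with $\mu\ne\mu_*$. Strict convexity of $F$ gives $U_\mu(\ell)<0$. Hence $\mu_*$ is the only global maximum of the half-width.

Next take $\phi=\partial_\mu^2U_\mu$, for which $-\Delta\phi-V\phi=F''(U)\psi^2$. This gives $\ell''(\mu_*)<0$.

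Finally take $\phi=\partial_{A_1}U_\mu$, which satisfies $\phi=\mathrm{const}-y_1^2/2-G*(V\phi)$. Let $\vartheta$ be the polar angle in the $y$-plane. The Fourier modes decouple, and Lemma \ref{le:nodal} leaves only $\phi=\phi_0+\phi_2\cos2\vartheta$, with radial $\phi_0,\phi_2$. Since $-\Delta\phi_0-V\phi_0=1$, Eq.\ (\ref{green}) gives $\phi_0(\ell)<0$. The function $\phi_2\cos2\vartheta$ solves the homogeneous equation, and $\phi_2\sim-|y|^2/4$ at infinity. Its positive part in the sector $|\vartheta|<\pi/4$ has compact support and vanishes by Lemma \ref{le:half}. So $\phi_2\le0$, and $\partial_{A_1}\ell<0$.

We have shown that $k_0$ has a single global minimum, that this minimum is nondegenerate, and that $\partial_{A_1}k_0>0$ there. At the same point $M_0'>0$, because $\ell'=0$ and $\int V\psi>0$. The estimates in Proposition \ref{pr:curve} are locally uniform in $A_1$. All these properties therefore persist for $A_1$ near $A_2$.

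For $f\in C^2$, the convergence in the proof of Theorem \ref{th:main} holds with two derivatives in $(\rho_\mathrm{c},\delta)$. So the properties persist for small $\eps$ as well. Statements (i) and (ii) follow by Taylor expansion of $K$ at its minimum; note that $A_2$ and $F$ do not depend on $\delta$. For a polytrope, rescaling $U$ and $y$ in Eq.\ (\ref{P}) sets both $A_2$ and the coefficient in $F$ to one. Only $\Gamma$ and $A_1/A_2$ remain.
\end{proof}

The condition $A_1>0$ is also what decides whether light tori exist.

\begin{proposition}
\label{pr:end}
Suppose that $A_1<0$. For each $L$ there is $\rho_L>0$ such that, for small $\eps$, no $L$-slender solution has $\max\rho\le\rho_L$.
\end{proposition}

\begin{proof}
As in the proof of Theorem \ref{th:main}(ii), the edge conditions bound $c_0$ and $c_1$, so Eq.\ (\ref{limit}) applies. Subtract from its value at $y=0$ the mean of its values at $(\pm1,0)$. This gives
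\[
\eps^{-2}\ln h(x_0)=A_1/2+O(\rho_L)+o(1),
\]
which is negative for small $\rho_L$ and $\eps$. There would be no fluid on the central circle.
\end{proof}

\section{Keplerian and other rotation laws}
\label{sec:kep}

The family of laws of \cite{KM}, used in \cite{KMM}, is
\begin{equation}
\label{law}
j=-\frac{\partial_\Omega\ln\Theta}{\kappa(1+\delta)},\qquad \Theta=1-\omega^2-\kappa P,\qquad P=w\,\Omega^{1+\delta}(1-\omega)^{1-\delta},\qquad \omega=\ar\Omega .
\end{equation}
Our $w$ stands for $w^{1-\delta}$ of those papers. The law called $j_\mathrm{KM}$ in \cite{KMM} has $\kappa=(1-3\delta)/(1+\delta)$. The law $j_\mathrm{Sh}$, equivalent to that of \cite{Fuji}, has $\ar=0$ and $\kappa=1/(1+\delta)$. Keplerian laws have $\delta=-1/3$ and $\kappa=3$. The geodesic law $j_\K$ is the Keplerian law with $\ar=a$ and $w=1$ \cite{KKMMOP}.

Put $\lambda=\Omega j$ and $\Upsilon=\Omega\,\partial_\Omega\lambda$. At the orbit, $\lambda$ has the geodesic value
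\begin{equation}
\lambda=\frac{R^2-2a\sqrt R+a^2}{R^3-3R^2+2aR^{3/2}} .
\end{equation}
Since $\Phi_{\Omega\Omega}=X/\mathcal N+2j^2$, we have
\begin{equation}
\label{Lam}
\Omega^2\Lambda=X\Omega^2/\mathcal N+\lambda+2\lambda^2-\Upsilon,\qquad \Omega^2(\Lambda_\K-\Lambda)=\Upsilon-\Upsilon_\K .
\end{equation}
The law enters $A_1$ only through $\Upsilon$. In the admissible range $A_1$ increases with $\Upsilon$.

For $\ar=0$ one finds $\Upsilon=(1+\delta)\lambda(1+\kappa\lambda)$. Thus $\partial_\delta\Upsilon=\lambda$ for $j_\mathrm{Sh}$, and $\partial_\delta\Upsilon=\lambda(1-3\lambda)$ for $j_\mathrm{KM}$. The hypothesis $\partial_\delta A_1>0$ of Theorem \ref{th:fold} always holds for the first law, and for the second if $\lambda<1/3$. The pair of solutions then exists for $\delta<\delta_*$, and $\delta_*$ grows with the entropy. Both features agree with the numerical diagrams of \cite{KMM}.

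As an example, take $a=0$ and $j_\mathrm{Sh}$. Then $\lambda=1/(R-3)$, and
\begin{equation}
\frac{A_1}{A_2}=\left(1-\frac2R\right)\frac{1+3(\delta-\lambda)}{1-(\delta-\lambda)} .
\end{equation}
Theorem \ref{th:main} applies for $-1/3<\delta-\lambda<1$, and Theorem \ref{th:fold} applies near $\delta=\lambda+1/(2R-3)$. For any spin, and any fixed $\ar$, $\kappa\ne0$ and $|\delta|<1$, we have $\Upsilon/\lambda\to1+\delta$ as $R\to\infty$. Hence $A_1/A_2\to(1+3\delta)/(1-\delta)$. All laws with $-1/3<\delta<1$ are admissible on distant orbits, and for polytropes Theorem \ref{th:fold} covers a neighborhood of $\delta=0$ there.

The Keplerian exponent is the borderline of this range and requires an exact computation.

\begin{theorem}
\label{th:kep}
Let $0<a<1$, and take any corotating timelike circular orbit. Every Keplerian law with $0\le\ar<a$ is admissible there. Consequently, light and heavy Keplerian tori exist, and they are joined through a critical solution as in Theorem \ref{th:main}. For $\ar=a$ one has $A_1=0$. For $\ar$ slightly larger than $a$ one has $A_1<0$, and light tori are absent in the sense of Proposition \ref{pr:end}.
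\end{theorem}

\begin{proof}
Let $z=\omega/(1-\omega)$. For a Keplerian law, $\lambda\Theta=\omega^2+(1-2z)P$ and $\Theta=1-\omega^2-3P$. Solving for $\Theta$ and $P$ gives
\begin{equation}
\label{ThP}
\Theta=\frac{1-z}{(1+z)(3\lambda+1-2z)},\qquad \frac P\Theta=\frac{(1+2z)\lambda-z^2}{1-z^2} .
\end{equation}
Both are positive for $0\le z<\min(1,\lambda)$. In this range $w_0>0$ exists, and $\partial_wj\neq0$ because $\partial_P\lambda=(1-2\omega)/\Theta^2>0$.

Differentiate $\lambda\Theta$, using
\[
\Omega\,\partial_\Omega\Theta=-2\lambda\Theta,\qquad \Omega\,\partial_\Omega P=\tfrac23(1-2z)P,\qquad \Omega\,\partial_\Omega z=z(1+z),
\]
and insert Eq.\ (\ref{ThP}). The result is
\begin{equation}
\label{Ups}
\Upsilon=2\lambda^2+\frac23\,\frac{(1-6z+2z^2)\lambda+z^2(2-z)}{1-z} .
\end{equation}
At fixed $\lambda$,
\[
\frac{\partial\Upsilon}{\partial z}=-\frac23\left[2(\lambda-z)+\frac{3\lambda-2z+z^2}{(1-z)^2}\right]<0\qquad\text{for }z<\min(1,\lambda).
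\]

The geodesic law has $z=z_\K=aR^{-3/2}$. The inequality $\lambda\ge1/R$ is equivalent to $(3\sqrt R-a)(\sqrt R-a)\ge0$, which holds because $R>1$. Hence $z_\K<\min(1,\lambda)$. Since $z$ increases with $\ar$, Eq.\ (\ref{Lam}) shows that $\Lambda<\Lambda_\K$ for $0\le\ar<a$. It also shows that $\Lambda=\Lambda_\K$ for $\ar=a$, and that $\Lambda>\Lambda_\K$ just above this value.

It remains to check that $\Lambda>0$. For $0\le z\le z_\K$ we have $\Upsilon\le2\lambda^2+2\lambda/3$, so Eq.\ (\ref{Lam}) gives $\Omega^2\Lambda>\lambda/3$.
\end{proof}

For slender tori this confirms the conjecture of \cite{KMM} that a critical Keplerian solution exists. It also places the end of the light branch at $\ar=a$. For comparison, the thick light disks computed in \cite{KMM} for $a=0.8$ become negligible at $\ar\approx0.788$.

There are Keplerian laws to which Theorem \ref{th:fold} applies as well. Take $a=0$, so that $\Omega^2\Lambda=2\lambda+2\lambda^2-\Upsilon$. Let $z$ decrease from zero to the negative root of $(1+2z)\lambda=z^2$. By Eq.\ (\ref{ThP}), $w_0$ exists up to that root. By Eq.\ (\ref{Ups}), $\Upsilon$ increases from $\Upsilon_\K$ to $2\lambda^2+2\lambda$, so $\Lambda$ decreases from $\Lambda_\K$ to zero. For every $R>3$ there is therefore a negative $\ar$ with $A_1=A_2$.

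\section{Concluding remarks}

We have constructed exact solutions of the Einstein-Euler equations that describe a fluid torus around a rotating black hole. In the slender regime the bifurcation observed in \cite{KMM} is now a theorem, and so is the absence of slender solutions beyond the critical point.

The mechanism is that the width of a torus with a given equation of state has a maximum. A dilute torus is confined by the tidal field, and it widens as its density grows. A dense one is confined by its own gravity, and it shrinks. The masses on both branches are $O(\eps^2)$, so the bifurcation does not need a massive disk. In this it differs from the bifurcation at fixed maximal density found in \cite{DKM}, which involves very heavy tori. In our regime the central density labels the solutions uniquely.

Several questions remain open. Our results require small $\eps$, and hence small $K$, and we give no numerical bound on $\eps$. They do not reach the ratio $r_2/r_1=20$ used in \cite{KMM}. Nonexistence is proved only among slender solutions. For cross sections far from round we obtain at least two solutions, but we have not excluded further turning points or a degenerate minimum of $K$. The stability of the two branches has not been addressed.

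\end{document}
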